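\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\En}{\mathscr E}
\newcommand{\Lie}{\mathcal L}
\newcommand{\D}{\mathcal D}
\newcommand{\bK}{\mathbf K}
\newcommand{\bB}{\mathbf B}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}

\title{Linear stability of gravity in convex cavities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Dirichlet wall is a timelike boundary of spacetime whose induced metric is held fixed. Such walls can make empty space unstable, and their stability has been decided for highly symmetric shapes by separation of variables. We prove that every strictly convex cavity in Minkowski space, and every strictly convex cavity around the center of anti-de Sitter space, is linearly stable in all spacetime dimensions at least four. Up to gauge, each solution of the linearized Einstein equations stays bounded with all its derivatives and expands into normal modes with a discrete set of real frequencies. The proof rests on a conserved energy for the curvature, whose boundary term is positive by Alexandrov's inequality for mixed discriminants.
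\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gravity in a box}

The most direct way to confine a gravitational field is to prescribe the metric induced on a timelike hypersurface. This boundary condition underlies York's canonical ensemble for black holes \cite{York} and the quasilocal energy of Brown and York \cite{BrownYork}. It behaves quite differently from the Dirichlet condition for a scalar field. In riemannian signature it is not elliptic \cite{Anderson,Witten}, and in lorentzian signature it is not well posed in general \cite{AnAnderson1}. An and Anderson \cite{AnAnderson2} recently obtained well-posedness for short times, provided that the Brown--York tensor of the wall has the signature of the induced metric.

The long-time behavior is a separate problem, even for the linearized equations. Andrade, Kelly, Marolf, and Santos \cite{AKMS} studied it for flat and spherical walls in Minkowski and anti-de Sitter space. They found that the interior of a round cavity is linearly stable, whereas its exterior carries exponentially growing modes. If one fixes the conformal class and the mean curvature of the wall instead of its metric, then even the round cavity is unstable \cite{AGM,LSW}. These results depend on separation of variables. As far as we know, it has remained open whether a convex cavity of general shape is stable. We show that it is.

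Let $n\geq3$, and let $(\Omega,g_0)$ be a convex body in euclidean space $\R^n$ or in hyperbolic space $\mathbb H^n$ whose boundary $\Sigma$ is smooth with positive principal curvatures. In the first case put $\kappa=0$ and $N=1$. In the second put $\kappa=-1$ and $N=\cosh\operatorname{dist}(o,\cdot)$, where $o$ is an interior point of $\Omega$. Then
\[
M=\R\times\Omega,\qquad g=-N^2dt^2+g_0,
\]
is a region of Minkowski or anti-de Sitter space, of constant curvature $\kappa$. We call $M$ a \emph{convex cavity} and $\T=\R\times\Sigma$ its \emph{wall}. By a \emph{solution} we mean a smooth, possibly complex, symmetric $2$-tensor $h$ on $M$ with
\begin{equation}\label{eq:problem}
\left.\frac{d}{ds}\right|_{s=0}\Ric(g+sh)=n\kappa h,\qquad h|_{T\T}=0.
\end{equation}
A solution is \emph{pure gauge} if $h=\Lie_Xg$ for a vector field $X$ that vanishes on $\T$. Pointwise norms of derivatives refer to the riemannian metric $dt^2+g_0$.

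\begin{MainTheorem}\label{thm:bounded}
Let $M$ be a convex cavity. Every solution $h$ differs by a pure gauge solution from a solution $h^\circ$ all of whose derivatives are bounded on $M$. More precisely, for each $m$ there are $m'$ and $C$, depending only on $M$ and $m$, such that
\[
\sup_M|\nabla^mh^\circ|\leq C\sum_{j\leq m'}\max_{\{0\}\times\Omega}|\nabla^jh|.
\]
\end{MainTheorem}

A \emph{mode} of frequency $\omega\in\mathbb C$ is a solution with $\partial_th=-i\omega h$.

\begin{MainTheorem}\label{thm:modes}
Let $M$ be a convex cavity.
\begin{enumerate}
\item[(a)] The frequencies of the modes that are not pure gauge are real and have no finite accumulation point. Modulo gauge, each has finite multiplicity.
\item[(b)] For every solution $h$, the solution $h^\circ$ is the sum of a series of modes that converges uniformly on $M$ with all derivatives.
\end{enumerate}
\end{MainTheorem}

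In Minkowski space we also exclude growing modes under the condition of An and Anderson alone, which for $n\geq4$ is weaker than convexity; see Proposition~\ref{prop:BY}. Our results concern the linearized equations only. We do not treat the existence of solutions with given initial data, for which we refer to \cite{AnAnderson2}.

\subsection{A positive energy for the curvature}

Two tensors derived from $h$ are gauge invariant: the linearized Weyl tensor $W$ and the variation $K'$ of the second fundamental form of the wall. With respect to $e_0=N^{-1}\partial_t$, the first splits into the tensors
\[
E_{ij}=W_{0i0j},\qquad F_{ijk}=W_{0ijk},\qquad S_{ijkl}=W_{ijkl}
\]
on $\Omega$, and the second into the tensors
\[
\varphi=K'_{00},\qquad w_a=K'_{0a},\qquad B_{ab}=K'_{ab}
\]
on $\Sigma$. Let $\nu$ be the outer unit normal of $\Sigma$ and $A$ its shape operator, and set
\[
H=\tr A,\qquad \mu=\nu(\log N),\qquad P=HI-A,\qquad \Pi=P+\mu I.
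\]
Let $s_j$ be the symmetric $j$-linear form on symmetric matrices for which $s_j(X,\dots,X)$ is $j!$ times the $j$th elementary symmetric function of the eigenvalues of $X$. For real $h$ define
\begin{gather}
q=H\varphi^2+\Pi(w,w)-\mu s_2(B,B)-\tfrac12s_3(A,B,B),\label{eq:q}\\
\En(h)=\int_{\{t\}\times\Omega}N^3\left(\tfrac12|E|^2+\tfrac12|F|^2+\tfrac18|S|^2\right)+\int_{\{t\}\times\Sigma}N^3q.\label{eq:energy}
\end{gather}
For complex $h$ put $\En(h)=\En(\operatorname{Re}h)+\En(\operatorname{Im}h)$. Theorems \ref{thm:bounded} and \ref{thm:modes} will be deduced from the following statement.

\begin{MainTheorem}\label{thm:energy}
Let $h$ be a solution in a convex cavity.
\begin{enumerate}
\item[(a)] \emph{Conservation.} $\En(h)$ does not depend on $t$.
\item[(b)] \emph{Positivity.} $\En(h)\geq0$, with equality if and only if $h$ is pure gauge.
\end{enumerate}
\end{MainTheorem}

\subsection{Our methods}

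The first integral in \eqref{eq:energy} is the Bel--Robinson energy. See \cite{Senovilla} for its higher-dimensional form and \cite{HLSW} for its use in anti-de Sitter space with boundary conditions at infinity. It is not conserved, since curvature flows through a Dirichlet wall. Our main observation is that the Gauss and Codazzi equations turn this flux into an exact time derivative. The resulting energy resembles the one used by Christodoulou and Lindblad \cite{ChristodoulouLindblad} for the free surface of a liquid, with convexity in the role of the Taylor sign condition.

The last two terms of $q$ have no sign on their own. However, the constraint equation on the wall says that a certain mixed discriminant vanishes, and Alexandrov's inequality then supplies the sign. That inequality is the degree one case of the Hodge--Riemann relations of linear algebra. Combining such a pointwise inequality with an integral formula goes back to Blaschke's proof of the infinitesimal rigidity of ovaloids. In higher degrees, and together with elliptic estimates, the technique is used by Bernig, Kotrbat\'y, and Wannerer \cite{BKW}.

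Convexity also enters the positivity theorems for quasilocal mass of Shi and Tam \cite{ShiTam} and of Wang and Yau \cite{WangYau}. These concern the Hamiltonian itself and rest on positive mass arguments. The energy $\En$ involves one more derivative, and its positivity is pointwise. We pass from $\En$ to spatial derivatives by an overdetermined elliptic system coupling $W$ and $K'$, and from these two fields to $h$ by a gauge for the linearized Cartan connection.

\subsection{Organization of the article}

Section~\ref{s:background} fixes the notation and lists the equations satisfied by $W$ and $K'$. Conservation of the energy is proved in Section~\ref{s:conservation} and its positivity in Section~\ref{s:positivity}. Section~\ref{s:bounds} contains the proof of Theorem~\ref{thm:bounded}. In Section~\ref{s:spectral} we prove Theorem~\ref{thm:modes} and weaken the convexity assumption.

\section{Background and notation}\label{s:background}

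Nothing in this section or the next uses the convexity of $\Omega$.

\subsection{The geometry of the wall}

We use local orthonormal frames that are independent of $t$. The indices $i,j,k,l$ refer to $\Omega$, the indices $a,b,c$ to $\Sigma$, and $\alpha,\beta,\gamma,\delta$ to $\T$. Repeated Latin indices are summed. The symbols $\nabla$ and $\Div$ refer to $\Omega$ or to $\Sigma$, according to the tensor they act on, and a dot stands for $N^{-1}\partial_t$. Let $z=\nabla\log N$, so that $z=\zeta+\mu\nu$ along $\Sigma$ with $\zeta$ tangent to $\Sigma$. The Levi-Civita connection $\bar\nabla$ of $g$ satisfies
\begin{equation}\label{eq:connection}
\bar\nabla_0e_0=z,\qquad\bar\nabla_0e_i=z_ie_0,\qquad\bar\nabla_ie_0=0.
\end{equation}
The connection $D$ of the wall satisfies the same equations with $\zeta$ in place of $z$.

Our sign convention is that $R_{ijij}$ (no sum) is a sectional curvature. The second fundamental form $K=g(\bar\nabla\nu,\cdot)$ of the wall has components $K_{00}=-\mu$, $K_{0a}=0$, and $K_{ab}=A_{ab}$. The equations of Gauss and Codazzi read
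\begin{equation}\label{eq:GC}
R^\T_{\alpha\beta\gamma\delta}=R_{\alpha\beta\gamma\delta}+K_{\alpha\gamma}K_{\beta\delta}-K_{\alpha\delta}K_{\beta\gamma},\qquad
R_{\alpha\beta\gamma\nu}=D_\alpha K_{\beta\gamma}-D_\beta K_{\alpha\gamma}.
\end{equation}
Since the curvature is constant, $DK$ is totally symmetric. Hence so is $\nabla A$, and
\begin{equation}\label{eq:backgroundCodazzi}
\Div P=0,\qquad\nabla\mu=(A-\mu I)\zeta.
\end{equation}

\subsection{The gauge invariant fields}

Let $h$ be a real solution and $g_s=g+sh+O(s^2)$. We define $K'$ as the derivative at $s=0$ of the second fundamental form of $\T$, and $W$ as the derivative of
\[
R(g_s)(U_1,U_2,U_3,U_4)-\kappa\big(g_s(U_1,U_3)g_s(U_2,U_4)-g_s(U_1,U_4)g_s(U_2,U_3)\big).
\]
The latter tensor is zero for $s=0$. Therefore $W$ has the symmetries of a curvature tensor and satisfies the second Bianchi identity for $\bar\nabla$. By \eqref{eq:problem} it is trace-free, and so it is divergence-free. Both $W$ and $K'$ vanish if $h$ is pure gauge.

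We abbreviate
\[
\hat B=B-(\tr B)I,\qquad G=HB+(\tr B)A-AB-BA,
\]
and $(d^\nabla B)_{abc}=\nabla_aB_{bc}-\nabla_bB_{ac}$. On the wall we put $v_a=W_{0a0\nu}$ and $Y_{ab}=W_{0ab\nu}$.

\begin{lemma}\label{lem:wall}
On the wall, $W_{\alpha\beta\gamma\delta}$ and $W_{\nu\alpha\nu\beta}$ are pointwise linear functions of $K'$. In particular,
\begin{equation}\label{eq:Gauss}
\begin{aligned}
W_{0a0b}&=(\mu B-\varphi A)_{ab},& W_{0abc}&=w_cA_{ab}-w_bA_{ac},\\
W_{\nu0\nu a}&=(Pw)_a,& W_{\nu a\nu b}&=(\mu B-\varphi A+G)_{ab}.
\end{aligned}
\end{equation}
Moreover $W_{abc\nu}=(d^\nabla B)_{abc}$ and
\begin{equation}\label{eq:Codazzi}
v=\dot w-\nabla\varphi-(B+\varphi I)\zeta,\qquad
Y_{ab}=\dot B_{ab}-\nabla_aw_b-\zeta_aw_b-\zeta_bw_a.
\end{equation}
Finally, the following constraints hold:
\begin{equation}\label{eq:constraints}
H\varphi=\langle\Pi,B\rangle,\qquad\tr Y=0,\qquad v=\Div\hat B.
\end{equation}
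\end{lemma}

\begin{proof}
The induced metric of the wall does not vary. Differentiating \eqref{eq:GC} thus gives
\begin{gather*}
W_{\alpha\beta\gamma\delta}=-K_{\alpha\gamma}K'_{\beta\delta}-K'_{\alpha\gamma}K_{\beta\delta}+K_{\alpha\delta}K'_{\beta\gamma}+K'_{\alpha\delta}K_{\beta\gamma},\\
W_{\alpha\beta\gamma\nu}=D_\alpha K'_{\beta\gamma}-D_\beta K'_{\alpha\gamma}.
\end{gather*}
As $W$ is trace-free, $W_{\nu\alpha\nu\beta}=W_{0\alpha0\beta}-W_{c\alpha c\beta}$. This proves the first assertion and \eqref{eq:Gauss}. The formulas \eqref{eq:Codazzi} follow with the help of \eqref{eq:connection}. Since $\tr G=2\langle P,B\rangle$, the three constraints are the trace conditions $W_{\nu a\nu a}=W_{\nu0\nu0}$, $W_{0aa\nu}=0$, and $W_{abb\nu}=W_{a00\nu}$.
\end{proof}

\subsection{Mixed discriminants}

On $m\times m$ matrices, $s_j(X_1,\dots,X_j)$ is for $j\leq m$ a positive multiple of the mixed discriminant of $X_1,\dots,X_j$ and $m-j$ copies of $I$. It vanishes for $j>m$, and
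\[
s_j(X_1,\dots,X_{j-1},I)=(m-j+1)s_{j-1}(X_1,\dots,X_{j-1}).
\]
We have $s_2(A,B)=\langle P,B\rangle$ and $s_2(B,B)=-\langle\hat B,B\rangle$. Furthermore,
\begin{equation}\label{eq:Q}
s_3(A,B,\cdot)=\langle Q,\cdot\rangle,\qquad\text{where }Q=\langle P,B\rangle I-G.
\end{equation}

\begin{theorem}[Alexandrov, see {\cite[Section 5.5]{Schneider}}]\label{thm:Alexandrov}
Let $2\leq j\leq m$, let $C_0,\dots,C_{j-2}$ be positive definite $m\times m$ matrices, and put $\mathbf C=(C_1,\dots,C_{j-2})$. For every symmetric $X$,
\[
s_j(X,C_0,\mathbf C)^2\geq s_j(X,X,\mathbf C)\,s_j(C_0,C_0,\mathbf C),
\]
with equality only if $X$ is a multiple of $C_0$. In particular, if $X\neq0$ and $s_j(X,C_0,\mathbf C)=0$, then $s_j(X,X,\mathbf C)<0$.
\end{theorem}

\section{The conservation law}\label{s:conservation}

We first compute the flux of the Bel--Robinson energy and then integrate it over $\Sigma$. Throughout this section $h$ is a real solution.

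\subsection{The interior}

Define vector fields on $\Omega$ by
\[
J'_k=E_{ij}F_{ikj},\qquad J''_l=\tfrac12S_{lijk}F_{ijk},\qquad J=J'+J''.
\]

\begin{lemma}\label{lem:interior}
The density $e=\frac12|E|^2+\frac12|F|^2+\frac18|S|^2$ satisfies $\partial_t(N^3e)=\Div(N^4J)$.
\end{lemma}

\begin{proof}
Written out with \eqref{eq:connection}, the Bianchi identity and the vanishing of the divergence of $W$ give
\begin{gather}
\dot E_{ij}=\nabla_kF_{jki}+z_k(F_{jki}+F_{ikj}),\label{eq:Edot}\\
\dot F_{ijk}-z_lS_{lijk}-z_jE_{ik}+z_kE_{ij}=\nabla_jE_{ik}-\nabla_kE_{ij}=\nabla_lS_{lijk},\label{eq:Fdot}\\
\dot S_{lijk}=\nabla_lF_{ijk}-\nabla_iF_{ljk}+z_lF_{ijk}-z_iF_{ljk}+z_jF_{kli}-z_kF_{jli}.\label{eq:Sdot}
\end{gather}
Using the mean of the two expressions on the right of \eqref{eq:Fdot}, we find
\begin{align*}
\langle E,\dot E\rangle&=E_{ij}\nabla_kF_{ikj}+2\langle z,J'\rangle,\\
\langle F,\dot F\rangle&=F_{ikj}\nabla_kE_{ij}+\tfrac12F_{ijk}\nabla_lS_{lijk}+2\langle z,J\rangle,\\
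\tfrac14\langle S,\dot S\rangle&=\tfrac12S_{lijk}\nabla_lF_{ijk}+2\langle z,J''\rangle.
\end{align*}
The sum is $\dot e=\Div J+4\langle z,J\rangle$, and we multiply it by $N^4$.
\end{proof}

\subsection{The flux through the wall}

\begin{proposition}\label{prop:flux}
We have
\[
\int_\Sigma N^4\langle J,\nu\rangle=-\frac{d}{dt}\int_\Sigma N^3q.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:wall},
\begin{align}
\langle J',\nu\rangle&=E_{ab}W_{0a\nu b}+E_{\nu a}W_{0\nu\nu a}=\langle Y,\varphi A-\mu B\rangle-P(w,v),\label{eq:fluxone}\\
\langle J'',\nu\rangle&=\tfrac12W_{\nu abc}W_{0abc}+W_{\nu ab\nu}W_{0ab\nu}\notag\\
&=w_bA_{ac}(d^\nabla B)_{bac}+\langle Y,\varphi A-\mu B-G\rangle.\notag
\end{align}
In the divergence of the tensor $Q$ from \eqref{eq:Q}, the derivatives of $A$ cancel because $\nabla A$ is totally symmetric. Since $v=\Div B-\nabla\tr B$, the remaining terms are
\[
(\Div Q)_b=-(Pv)_b-A_{ac}(d^\nabla B)_{bac}.
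\]
The symmetric tensor $Z=Q-2\varphi\Pi-2\mu\hat B$ differs from $2\varphi A-2\mu B-G$ by a multiple of $I$. As $\tr Y=0$, we obtain
\[
\langle J,\nu\rangle=\langle Y,Z\rangle-2P(w,v)-\langle w,\Div Q\rangle.
\]

Write $f_1\simeq f_2$ if $\int_\Sigma N^4(f_1-f_2)=0$. By \eqref{eq:Codazzi} and integration by parts,
\begin{align*}
\langle Y,Z\rangle&=\langle\dot B,Z\rangle-\langle\nabla w,Z\rangle-2Z(\zeta,w)\\
&\simeq\langle\dot B,Z\rangle+\langle w,\Div Z\rangle+2Z(\zeta,w).
\end{align*}
From \eqref{eq:backgroundCodazzi} and \eqref{eq:constraints} we get
\[
\Div Z=\Div Q-2\Pi\nabla\varphi-2\mu v-2(\varphi I+\hat B)(A-\mu I)\zeta.
\]
Insert this and use $v+\nabla\varphi=\dot w-(B+\varphi I)\zeta$. The result is
\[
\langle J,\nu\rangle\simeq\langle\dot B,Z\rangle-2\Pi(w,\dot w)+2\langle w,\Theta\zeta\rangle,
\]
where
\begin{align*}
\Theta&=Z+\Pi(B+\varphi I)-(\varphi I+\hat B)(A-\mu I)\\
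&=Q+\Pi B-\hat BA-\mu\hat B-H\varphi I\\
&=Q+G+(\mu\tr B-H\varphi)I=\big(\langle\Pi,B\rangle-H\varphi\big)I.
\end{align*}
Thus $\Theta=0$ by the first constraint. The same constraint gives $\langle\Pi,\dot B\rangle=H\dot\varphi$, and therefore
\[
\langle\dot B,Z\rangle=s_3(A,B,\dot B)-2H\varphi\dot\varphi+2\mu s_2(B,\dot B).
\]
Comparison with \eqref{eq:q} shows that $\langle J,\nu\rangle\simeq-\dot q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}(a)]
Integrate Lemma~\ref{lem:interior} over $\Omega$ and apply Proposition~\ref{prop:flux}.
\end{proof}

\section{Positivity of the energy}\label{s:positivity}

We now show that $\En$ is non-negative and vanishes only if $W$ and $K'$ do. We then recover $h$, up to gauge, from these two fields.

\subsection{Facts from elliptic theory}

We write $\|\cdot\|_s$ for the Sobolev norms on $\Omega$ and $|\cdot|_r$ for those on $\Sigma$. For the following facts see \cite{Schwarz,Taylor}.

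Let $f$ be a differential form on $\Omega$, and let $f_\partial$ be either its pull-back to $\Sigma$ or its contraction with $\nu$. For integers $s\geq0$,
\begin{equation}\label{eq:Gaffney}
\|f\|_{s+1}\leq C\big(\|df\|_s+\|d^*f\|_s+|f_\partial|_{s+1/2}+\|f\|_0\big).
\end{equation}
If $f$ has degree $p$, if $f_\partial$ is the pull-back, and if $H^p(\Omega,\Sigma;\R)=0$, then the last term can be omitted. A vector field $V$ on $\Omega$ satisfies
\begin{equation}\label{eq:normaltrace}
|\langle V,\nu\rangle|_{-1/2}\leq C\big(\|V\|_0+\|\Div V\|_0\big).
\end{equation}
If a first order operator $L$ on $\Sigma$ has injective symbol, then its kernel consists of smooth sections, and $|u|_{r+1}\leq C(|Lu|_r+|u|_r)$ for all real $r$.

\begin{lemma}\label{lem:Codazzi}
In a convex cavity, every symmetric $2$-tensor $B$ on $\Sigma$ satisfies
\[
|B|_{r+1}\leq C\big(|d^\nabla B|_r+|\langle\Pi,B\rangle|_{r+1}+|B|_r\big).
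\]
If $\Omega\subset\R^3$, the last term can be omitted.
\end{lemma}

\begin{proof}
Consider the operator $B\mapsto(d^\nabla B,d\langle\Pi,B\rangle)$. Suppose that its symbol at $\xi\neq0$ annihilates $B$. Then $\xi_aB_{bc}=\xi_bB_{ac}$, so $B=c\,\xi\otimes\xi$, and $c\,\Pi(\xi,\xi)=0$. As $\Pi$ is positive definite, $B=0$. This proves the estimate.

If $\Omega\subset\R^3$, then $d^\nabla B=0$ and $\langle P,B\rangle=0$ are the equations for the variation of the second fundamental form under an infinitesimal bending of the ovaloid $\Sigma$. By Blaschke's rigidity theorem \cite[Chapter 12]{Spivak} they force $B=0$. The usual compactness argument now removes the last term.
\end{proof}

\subsection{The boundary form}

\begin{proposition}\label{prop:positive}
In a convex cavity, consider $q$ as a quadratic form on the triples $(\varphi,w,B)$ with $H\varphi=\langle\Pi,B\rangle$. If $\Omega\subset\R^3$, then $q=H\varphi^2+P(w,w)$. In all other cases $q$ is positive definite.
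\end{proposition}

\begin{proof}
Since $\Pi$ is positive definite, it suffices to consider $q_0=q-\Pi(w,w)$.

Let $\kappa=0$, so that $\mu=0$. If $n=3$, then $A$ and $B$ are $2\times2$ matrices and $s_3(A,B,B)=0$. If $n\geq4$, then
\[
s_3(B,I,A)=(n-3)H\varphi,\qquad s_3(I,I,A)=(n-2)(n-3)H.
\]
Theorem~\ref{thm:Alexandrov} yields $s_3(A,B,B)\leq H\varphi^2$, and hence $q_0\geq\frac12H\varphi^2$. If $q_0=0$, then $\varphi=0$ and $s_3(A,B,B)=0$, and the last assertion of that theorem gives $B=0$.

Let $\kappa=-1$. Then $\mu>0$, because $o$ is an interior point of the convex body $\Omega$. Form the $n\times n$ matrices
\[
\bK=\begin{pmatrix}\mu&0\\0&A\end{pmatrix},\qquad
\bB=\begin{pmatrix}-\varphi&0\\0&B\end{pmatrix}.
\]
The first is positive definite, and
\begin{align*}
s_2(\bB,\bK)&=\langle\Pi,B\rangle-H\varphi=0,\\
s_2(\bB,\bB)&=s_2(B,B)-2\varphi\tr B,\\
s_3(\bB,\bB,\bK)&=s_3(A,B,B)+\mu s_2(B,B)-2\varphi\langle P,B\rangle.
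\end{align*}
Using the constraint once more, we see that
\[
2q_0=-s_3(\bB,\bB,\bK)-\mu s_2(\bB,\bB).
\]
We also have $s_3(\bB,I,\bK)=(n-2)s_2(\bB,\bK)=0$. By Theorem~\ref{thm:Alexandrov}, both $s_3(\bB,\bB,\bK)$ and $s_2(\bB,\bB)$ are negative unless $\bB=0$.
\end{proof}

\subsection{Recovering the metric}

The next lemma uses convexity only through the fact that $H^1(\Omega,\Sigma;\R)=0$.

\begin{lemma}\label{lem:gauge}
There is a linear map $h\mapsto h^\circ$ on the space of solutions that commutes with time translations, such that $h-h^\circ$ is pure gauge and, for all $t$ and all integers $s\geq0$,
\[
\|h^\circ(t)\|_{s+1}\leq C_s\sum_{j=0}^1\big(\|\partial_t^jW(t)\|_s+|\partial_t^jK'(t)|_{s+1/2}\big).
\]
\end{lemma}

\begin{proof}
We may assume that $h$ is real. The connection
\[
\D_U(X,\Lambda)=\big(\bar\nabla_UX-\Lambda U,\ \bar\nabla_U\Lambda-R(U,X)\big)
\]
on $TM\oplus\mathfrak{so}(TM)$ is trivialized by its parallel sections $(X,\bar\nabla X)$, where $X$ is a Killing field. Extend $\nu$ to a $t$-independent vector field on $M$ and define an endomorphism $\eta$ of $TM$ by
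\[
2g(\eta U,V)=h(U,V)-h(U,\nu)g(\nu,V)+g(U,\nu)h(\nu,V).
\]
Then $\eta$ vanishes on $T\T$. Put $\Phi_s=\operatorname{id}+s\eta$ and $g_s=g(\Phi_s\cdot,\Phi_s\cdot)=g+sh+O(s^2)$. Conjugation with $\Phi_s$ turns the Levi-Civita connection of $g_s$ into a connection preserving $g$. Let $\lambda$ be its derivative at $s=0$. Then $\theta=(\eta,\lambda)$ is a $1$-form with values in $TM\oplus\mathfrak{so}(TM)$, and the two components of $d^\D\theta(U,V)$ are
\[
d^{\bar\nabla}\eta(U,V)+\lambda(U)V-\lambda(V)U,\qquad
d^{\bar\nabla}\lambda(U,V)-R(\eta U,V)-R(U,\eta V).
\]
The first is the variation of the torsion, hence zero. The second is $W(U,V)$, viewed as an endomorphism. For $U,V$ tangent to the wall we have $\eta U=0$ and $\lambda(U)V=-K'(U,V)\nu$. So $d^\D\theta$ is a pointwise linear function of $W$, and the pull-back of $\theta$ to $\T$ is a pointwise linear function of $K'$.

In a parallel frame, $\theta$ is a tuple of ordinary $1$-forms and $d^\D=d$. On each slice $\{t\}\times\Omega$, solve a Dirichlet problem to find the section $u=(X,\Lambda)$ that vanishes on $\Sigma$ and for which the spatial part $\psi$ of
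\[
\theta-\D u=\psi+f\,dt
\]
is coclosed. This section is smooth and does not depend on the parallel frame, so the construction commutes with time translations. Put $h^\circ=h-\Lie_Xg$. This is twice the symmetric part of the first component of $\theta-\D u$.

By invariance it is enough to prove the estimate at $t=0$. Since $u$ vanishes on $\T$, the forms $\theta-\D u$ and $\theta$ have the same differential and the same pull-back to $\T$. Thus \eqref{eq:Gaffney}, without its last term, bounds $\psi$ and $\partial_t\psi$ as required. The spatial differential of $f$ is $\partial_t\psi-d\theta(\partial_t,\cdot)$, and $f=\theta(\partial_t)$ on $\Sigma$. Hence $f$ is bounded in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}(b)]
By \eqref{eq:constraints} and Proposition~\ref{prop:positive} we have $\En(h)\geq0$. If $\En(h)=0$, then $W$, $\varphi$, and $w$ vanish at all times. So does $B$, by Proposition~\ref{prop:positive} or, if $\Omega\subset\R^3$, by Lemmas \ref{lem:wall} and \ref{lem:Codazzi}. Lemma~\ref{lem:gauge} gives $h^\circ=0$, so $h$ is pure gauge. The converse follows from the gauge invariance of $W$ and $K'$.
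\end{proof}

\section{Uniform bounds}\label{s:bounds}

Along with $h$, each $\partial_t^jh$ is a solution and has its own conserved energy. In this section we trade time derivatives for space derivatives.

Call a norm of a field derived from $h$ \emph{controlled} if it is at all times at most
\[
C\sum_{j\leq m}\En(\partial_t^jh)^{1/2},
\]
with $C$ and $m$ independent of $h$ and $t$. If a norm of a field is controlled, then so is the same norm of its time derivative.

\begin{lemma}\label{lem:bootstrap}
Let $s\geq0$ be an integer and suppose that $\|W\|_s$ is controlled.
\begin{enumerate}
\item[(a)] The norms $|W_{\alpha\beta\gamma\nu}|_{s-1/2}$ are controlled.
\item[(b)] If $|K'|_{s-1/2}$ is controlled, then so is $|K'|_{s+1/2}$.
\item[(c)] If $|K'|_{s+1/2}$ is controlled, then so is $\|W\|_{s+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $s\geq1$ this is the trace theorem. For $s=0$, let $U_1,U_2,U_3$ be $t$-independent vector fields on $M$, and put $V_i=W(U_1,U_2,U_3,e_i)$. Since $W$ is divergence-free, $\Div V$ is a pointwise linear function of $W$ and $\partial_tW$. Now apply \eqref{eq:normaltrace}.

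(b) By (a), the norms $|\cdot|_{s-1/2}$ of $v$, $Y$, and $d^\nabla B$ are controlled. By \eqref{eq:Codazzi} the same holds for $\nabla\varphi$ and $\nabla w$. Hence $|\varphi|_{s+1/2}$ and $|w|_{s+1/2}$ are controlled. As $\langle\Pi,B\rangle=H\varphi$, Lemma~\ref{lem:Codazzi} takes care of $B$.

(c) Let $U_1,U_2$ be $t$-independent vector fields on $M$. Assume that, along the wall, $U_1$ is tangent and $U_2$ is either everywhere tangent or everywhere normal. Finitely many bivectors $U_1\wedge U_2$ of this kind span $\bigwedge^2TM$ at every point. It therefore suffices to estimate the $2$-form $f=W(\cdot,\cdot,U_1,U_2)$.

Let $f'$ and $f''$ be the restrictions of $f(e_0,\cdot)$ and $f$ to a slice. Because $W$ satisfies the Bianchi identity and is divergence-free, the spatial differentials and codifferentials of $f'$ and $f''$ are pointwise linear functions of $W$ and $\partial_tW$. If $U_2$ is tangent, then the pull-backs of $f'$ and $f''$ to $\Sigma$ involve only the components $W_{\alpha\beta\gamma\delta}$. If $U_2$ is normal, then their contractions with $\nu$ involve only the components $W_{\nu\alpha\nu\beta}$. In both cases these boundary values are pointwise linear functions of $K'$ by Lemma~\ref{lem:wall}, and \eqref{eq:Gaffney} applies.
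\end{proof}

\begin{proposition}\label{prop:controlled}
In a convex cavity, $\|W\|_s$, $|K'|_s$, and $\|h^\circ\|_s$ are controlled for every $s\geq0$.
\end{proposition}

\begin{proof}
Theorem~\ref{thm:energy}(a) and Proposition~\ref{prop:positive} show that $\|W\|_0$, $|\varphi|_0$, and $|w|_0$ are controlled. They give the same for $|B|_0$ unless $\Omega\subset\R^3$. In that case we use Lemma~\ref{lem:bootstrap}(a) and the second part of Lemma~\ref{lem:Codazzi} with $r=-1$. Thus $\|W\|_0$ and $|K'|_{-1/2}$ are controlled. Applying parts (b) and (c) of Lemma~\ref{lem:bootstrap} in turn, we control all Sobolev norms of $W$ and $K'$. The claim for $h^\circ$ follows from Lemma~\ref{lem:gauge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
By Proposition~\ref{prop:controlled}, all the norms $\|\partial_t^jh^\circ\|_s$ are controlled. By Sobolev embedding, so is the supremum over a slice of each derivative of $h^\circ$. It remains to evaluate the energies at $t=0$, where $\En(\partial_t^jh)^{1/2}$ is bounded by the derivatives of $h$ of order at most $j+2$.
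\end{proof}

\section{Spectral properties}\label{s:spectral}

\subsection{Expansion into modes}

Let $\mathscr S$ be the space of complex solutions modulo pure gauge solutions. By Theorem~\ref{thm:energy}, $\En$ is the squared norm of a hermitian inner product on $\mathscr S$. Let $\mathscr H$ be the completion. Time translations extend to a strongly continuous unitary group on $\mathscr H$. Its self-adjoint generator $T$ acts on $\mathscr S$ as $i\partial_t$.

\begin{lemma}\label{lem:compact}
For $\chi\in C_c^\infty(\R)$, the operator $\chi(T)$ is compact and preserves $\mathscr S$.
\end{lemma}

\begin{proof}
By Fourier inversion, $\chi(T)$ is the integral of the time translations against a Schwartz function. All derivatives of $h^\circ$ are bounded, so the corresponding integral of the translates of $h^\circ$ is again a solution. Hence $\chi(T)$ preserves $\mathscr S$.

The operators $T^j\chi(T)$ are bounded. By Proposition~\ref{prop:controlled}, the norms $\|W(0)\|_1$ and $|K'(0)|_1$ are therefore bounded on the image under $\chi(T)$ of the unit ball of $\mathscr S$. Since $\En\leq C(\|W(0)\|_0^2+|K'(0)|_0^2)$, Rellich's theorem shows that this image is precompact in $\mathscr H$.
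\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modes}]
By Lemma~\ref{lem:compact}, the spectrum of $T$ consists of real eigenvalues of finite multiplicity without finite accumulation point. A mode that is not pure gauge represents an eigenvector of $T$. This proves (a).

The projection onto an eigenspace has the form $\chi(T)$, so it preserves $\mathscr S$. Thus the class of a solution $h$ is an orthogonal sum of eigenvectors represented by solutions $h_\omega$. By Lemma~\ref{lem:gauge}, the map $h\mapsto h^\circ$ annihilates pure gauge solutions and commutes with time translations. Hence each $h_\omega^\circ$ is a mode. Since $\mathscr S$ lies in the domain of every power of $T$, the series converges with respect to each of the seminorms $\En(\partial_t^j\,\cdot)^{1/2}$. Proposition~\ref{prop:controlled}, applied to the remainders, shows that $\sum_\omega h_\omega^\circ$ converges to $h^\circ$ uniformly with all derivatives.
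\end{proof}

\subsection{Beyond convex cavities}

The Brown--York tensor $(\tr K)g|_\T-K$ of the wall has time component $-H$ and spatial part $\Pi$. In Minkowski space the condition of An and Anderson therefore holds if $P>0$, that is, if any $n-2$ principal curvatures of $\Sigma$ have positive sum.

\begin{proposition}\label{prop:BY}
Let $\Omega\subset\R^n$ be a compact connected domain with smooth boundary on which $P>0$. Then every mode in $\R\times\Omega$ with non-real frequency is pure gauge.
\end{proposition}

\begin{proof}
Here $z=0$. For a real solution, \eqref{eq:Edot} and \eqref{eq:Fdot} give $\partial_t(\frac12|E|^2+\frac14|F|^2)=\Div J'$. By \eqref{eq:fluxone}, \eqref{eq:Codazzi}, and \eqref{eq:constraints},
\[
\langle J',\nu\rangle=-\varphi\langle P,Y\rangle-P(w,v)=-\tfrac12\partial_t\big(H\varphi^2+P(w,w)\big)+\Div(\varphi Pw).
\]
Consequently,
\[
\int_\Omega\big(|E|^2+\tfrac12|F|^2\big)+\int_\Sigma\big(H|\varphi|^2+P(w,\bar w)\big)
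\]
is conserved for every complex solution. For a mode it is proportional to $e^{2t\operatorname{Im}\omega}$, so it vanishes if $\omega\notin\R$. As $P>0$ implies $H>0$, the fields $E$, $F$, $\varphi$, and $w$ are zero. Then \eqref{eq:Sdot} and \eqref{eq:Codazzi} give $\dot S=0$ and $\dot B=0$. Since $\omega\neq0$, we conclude that $W=0$ and $K'=0$.

The complement of $\Omega$ has no bounded component, for otherwise $H$ would be negative at a point of its closure farthest from the origin. By Lefschetz and Alexander duality, $H^1(\Omega,\Sigma;\R)=0$. Lemma~\ref{lem:gauge} now gives $h^\circ=0$.
\end{proof}

\begin{remark}
Section~\ref{s:conservation} applies to every static metric of constant curvature. Where $\mu<0$, as for a cavity around the center of the de Sitter static patch, $q$ can be indefinite, and we do not decide stability in general. Our proofs remain valid, however, whenever $\Omega$ is diffeomorphic to a ball, $H>0$, $\Pi>0$, and $q$ is positive definite subject to the constraint. These conditions are open, and they are invariant under simultaneous rescaling of $A$ and $\mu$. For $n\geq4$, Theorems \ref{thm:bounded} and \ref{thm:modes} therefore hold in any static region of constant curvature for all sufficiently small dilates, in normal coordinates, of a smooth body with positive principal curvatures.
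\end{remark}

\end{document}
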